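\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}

\setlist[enumerate]{leftmargin = 2em}
\numberwithin{equation}{section}

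\title[Pluriharmonicity of local energy minimizers]{Pluriharmonicity of local energy minimizers on homogeneous K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ohnita proved in 1987 that stable harmonic maps from $\CC\PP^n$ to any Riemannian manifold are pluriharmonic. We determine how far this extends among compact homogeneous K\"ahler manifolds of dimension $n \geq 2$. All local minimizers of the energy are pluriharmonic if and only if the domain is an irreducible Hermitian symmetric space of compact type, and all stable harmonic maps are pluriharmonic if and only if it is $\CC\PP^n$. The result on local minimizers also holds for Sobolev maps, and shows that their singular sets have codimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M, g, J)$ be a closed connected K\"ahler manifold of complex dimension $n$, and let $(N, h)$ be a Riemannian manifold. The energy of a map $\phi: M \to N$ is
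\[
E(\phi) = \frac{1}{2}\int_M |d\phi|^2 \, d\mu_g,
\]
and its critical points, the harmonic maps, are the solutions of $\tr_g \nabla d\phi = 0$. The complex structure singles out a stronger system. One calls $\phi$ \emph{pluriharmonic} if
\begin{equation}\label{eq:pluri}
\nabla d\phi(v, v) + \nabla d\phi(Jv, Jv) = 0 \quad \text{for all } v \in TM.
\end{equation}
The two notions agree when $n = 1$, but \eqref{eq:pluri} is overdetermined when $n \geq 2$. It is the analogue of holomorphicity for targets without a complex structure. Holomorphic maps between K\"ahler manifolds satisfy it, and by a theorem of Lichnerowicz~\cite{Li} they minimize energy in their homotopy classes.

Does a minimizing property force \eqref{eq:pluri}? Two such properties will concern us. A harmonic map is \emph{stable} if its second variation is non-negative. A smooth map is a \emph{local minimizer} if it has least energy in some neighborhood of itself in the $C^\infty$ topology. Homotopy minimizers are local minimizers, and local minimizers are stable.

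Ohnita~\cite{Oh} proved that every stable harmonic map from $\CC\PP^n$, with the Fubini--Study metric, is pluriharmonic, whatever the target. The first step of his proof works on all compact Hermitian symmetric spaces; see Burns--Burstall--de Bartolomeis--Rawnsley~\cite{BBBR} and Hoisington~\cite[Proposition 2.8]{Ho}. The second step uses that the isotropy group of $\CC\PP^n$ is all of $U(n)$. These works therefore leave open whether the theorem holds on the quadrics, the Grassmannians and the other Hermitian symmetric spaces. We settle this question, for both minimizing properties and for all compact homogeneous K\"ahler manifolds.

\begin{thm}\label{thm:main}
Let $M$ be a compact homogeneous K\"ahler manifold of complex dimension $n \geq 2$.
\begin{enumerate}
\item[(a)] Every local minimizer from $M$ to every Riemannian manifold is pluriharmonic if and only if $M$ is an irreducible Hermitian symmetric space of compact type.
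\vskip 1mm
\item[(b)] Every stable harmonic map from $M$ to every Riemannian manifold is pluriharmonic if and only if $M$ is $\CC\PP^n$ with a multiple of the Fubini--Study metric.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:main}
\begin{enumerate}
\item[(1)] The ``if'' part of (b) is Ohnita's theorem, which we quote. The other three implications are proved below.
\vskip 1mm
\item[(2)] All our counterexamples are embeddings into closed manifolds of dimension $2n$ or $2n + 1$. Those for (a) minimize energy in a whole $C^0$ neighborhood. Thus (a) is unchanged if the $C^\infty$ topology is replaced by any $C^k$ topology, $k \geq 0$.
\vskip 1mm
\item[(3)] By (a), the counterexamples for (b) on irreducible Hermitian symmetric spaces are stable without being local minimizers. So the positive part of (a) cannot be obtained from the second variation alone.
\end{enumerate}
\end{rmk}

The positive part of (a) does not need smoothness. For closed $N \subset \RR^m$, we call $\phi \in W^{1,2}(M, N)$ a \emph{$W^{1,2}$-local minimizer} if it has least energy in some neighborhood of itself in the strong topology of $W^{1,2}(M, N)$. The theory of Schoen--Uhlenbeck~\cite{SU} bounds the dimension of the singular set of such a map by $2n - 3$. We improve this by one, with no hypothesis on $N$.

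\begin{thm}\label{thm:sobolev}
Let $M$ be an irreducible Hermitian symmetric space of compact type, of complex dimension $n \geq 2$, and let $N$ be closed. Every $W^{1,2}$-local minimizer $\phi: M \to N$ is smooth and pluriharmonic outside a closed set of Hausdorff dimension at most $2n - 4$.
\end{thm}

Combined with known properties of pluriharmonic maps (\cite[Proposition 4.2]{Oh}, \cite[Lemma 6]{BBBR}), Theorem~\ref{thm:main}(a) also restricts the targets that admit local minimizers at all.

\begin{coro}\label{coro:dimension}
Let $M$ be as in Theorem~\ref{thm:sobolev}, and let $\phi: M \to (N, h)$ be a non-constant smooth local minimizer. Then $\phi^*h$ is a K\"ahler metric on a non-empty open subset of $M$. In particular $\dim N \geq 2n$.
\end{coro}

Results that derive a stronger equation from stability go back to Lawson--Simons~\cite{LS}, who showed that stable currents in $\CC\PP^n$ are complex. They summed the second variation over the vector fields $JZ$, with $Z$ running through an orthonormal basis of Killing fields. Related averages were used by Xin~\cite{Xi} for harmonic maps from spheres, by Siu--Yau~\cite{SY} for harmonic spheres in K\"ahler manifolds, and by Bourguignon--Lawson~\cite{BL} for Yang--Mills fields. The closest earlier work is~\cite{Oh, BBBR, Ho}. The last of these contains another proof of Ohnita's theorem, and determines the infimum of the energy in each homotopy class of maps from $\CC\PP^n$. We do not attempt a classification of non-homogeneous domains.

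\vskip 2mm
\noindent\textbf{Method.} The fields $JZ$ generate holomorphic automorphisms of $M$, and we study the function $a \mapsto E(\phi \circ a)$ on the automorphism group. The Lawson--Simons trace is the Laplacian of this function at the identity. On a Hermitian symmetric space the trace vanishes, and we use the finite form of this fact, which is a mean value identity. At a local minimizer it forces $\phi \circ a$ to be a local minimizer too, for all $a$ near the identity. Stability only gives the linearization of the resulting equations, which sees the isotropy Lie algebra. The full equations see the linear span of the isotropy \emph{group}, and by Burnside's theorem this contains every endomorphism.

The counterexamples show that both steps are optimal. If the isotropy algebra is smaller than $\mathfrak{u}(n)$, any tensor orthogonal to it is the second fundamental form of a stable map. If $M$ is a non-symmetric flag manifold, we compute the Lawson--Simons trace against the form induced by the moment map. The Hodge--Riemann relations show that it is non-zero, and this makes the identity a local minimizer for a non-K\"ahler metric on the target.

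\vskip 2mm
\noindent\textbf{Notation.} We write $\omega = g(J\cdot, \cdot)$, $\omega_k = \omega^k/k!$ and $\Theta = \omega_{n-1}$. We put $d^c = \sqrt{-1}(\overline\partial - \partial)$, so that $d^c u = -du \circ J = \iota_{\nabla u}\omega$ for a real function $u$. The Lie derivative is $\cL$. To a real symmetric $2$-tensor $s$ we attach the $(1,1)$-form
\[
s^J(v, w) = \tfrac{1}{2}\big(s(Jv, w) - s(v, Jw)\big).
\]
The identity component of the isometry group of $M$ is $K$. It carries the Haar probability measure $dk$, and its Lie algebra $\fk$ is viewed as the space of Killing fields. The identity component of the group of holomorphic automorphisms is the complex Lie group $G$, and $\fh$ is the space of real holomorphic vector fields. For a vector field $X$, we let $X^\perp$ be its component $L^2$-orthogonal to $\fh$. The $W^{1,2}$ norm is denoted $\|\cdot\|_1$. Homogeneous means that the holomorphic isometries act transitively.

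\vskip 2mm
\noindent\textbf{Organization.} Section~\ref{sec:homogeneous} recalls the structure of homogeneous K\"ahler manifolds and derives two averaging formulas. Section~\ref{sec:energy} collects what we need about the energy. Section~\ref{sec:positive} proves the positive results, including Theorem~\ref{thm:sobolev} and Corollary~\ref{coro:dimension}. Section~\ref{sec:examples} constructs the counterexamples and finishes the proof of Theorem~\ref{thm:main}.

\section{Review of homogeneous K\"ahler manifolds and some consequences}\label{sec:homogeneous}

The following facts are classical; see~\cite[Chapter 8]{Be}. The description of $\fh$ is the Matsushima--Lichnerowicz theorem for metrics of constant scalar curvature~\cite[Chapter 2]{Be}.

\begin{prop}\label{prop:structure}
A compact homogeneous K\"ahler manifold is the K\"ahler product of a flat torus and a simply connected compact homogeneous K\"ahler manifold. If $M$ is simply connected, the following hold.
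\begin{enumerate}
\item[(a)] $K$ is semisimple and $\fh = \fk \oplus J\fk$. If $\fk$ is not simple, then $M$ is a K\"ahler product of two factors of positive dimension.
\vskip 1mm
\item[(b)] Fix an invariant inner product on $\fk$ and an orthonormal basis $Z_1, \dots, Z_r$. There are functions $u_i$ of mean zero with $JZ_i = \nabla u_i$. The moment map $\mu = \sum_i u_i Z_i$ is an equivariant diffeomorphism onto an adjoint orbit, and identifies $\omega$, up to sign, with the Kirillov--Kostant--Souriau form.
\end{enumerate}
\end{prop}

Suppose $M$ is simply connected. Fix $o \in M$ and put $\lambda = \mu(o)$. Let $\fl$ be the centralizer of $\lambda$, and let $T$ be a maximal torus whose Lie algebra $\ft$ contains $\lambda$. Denote by $\Phi$ the set of real roots $\alpha$ with $\alpha(\lambda) > 0$. Then
\[
\fk = \fl \oplus \fm, \qquad T_oM \cong \fm = \bigoplus_{\alpha \in \Phi} \fm_\alpha,
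\]
where $\fm_\alpha$ is a real plane on which $\ad H$, for $H \in \ft$, generates rotation with speed $\alpha(H)$. These planes are non-trivial and pairwise inequivalent $T$-modules. Hence they are orthogonal and $J$-invariant, and
\begin{equation}\label{eq:no-invariant}
M \text{ has no non-zero $K$-invariant vector field or $1$-form.}
\end{equation}
At $o$ we have $\omega(\xi, \eta) = \pm\langle \lambda, [\xi, \eta] \rangle$ and $d\mu(\xi) = [\xi, \lambda]$. Therefore
\begin{equation}\label{eq:root-lengths}
g(\xi, \xi) = \alpha(\lambda)|\xi|^2, \qquad |d\mu(\xi)|^2 = \alpha(\lambda)^2|\xi|^2 \qquad \text{for } \xi \in \fm_\alpha,
\end{equation}
where $|\cdot|$ is the norm of $\fk$.

Our first averaging formula concerns the symmetric case.

\begin{lemm}\label{lemm:mean-value}
Let $M$ be a Hermitian symmetric space of compact type. Then for every $b \in G$,
\[
\int_K k^* b^* \Theta \, dk = \Theta.
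\]
\end{lemm}
\begin{proof}
The left-hand side is closed and $K$-invariant. It is cohomologous to $\Theta$, because $G$ and $K$ are connected. On a compact symmetric space the $K$-invariant forms are harmonic, so each cohomology class contains only one of them.
\end{proof}

The second formula measures the failure of Lemma~\ref{lemm:mean-value} in the non-symmetric case. It involves the $K$-invariant real $(1,1)$-form
\begin{equation}\label{eq:sigma}
\sigma = \sum_{i = 1}^r du_i \wedge d^c u_i.
\end{equation}

\begin{lemm}\label{lemm:trace}
Suppose that $M$ is simply connected and homogeneous, but not Hermitian symmetric. Then $n \geq 3$, $d\sigma \neq 0$, and
\begin{equation}\label{eq:trace}
\sum_{i = 1}^r \int_M (\cL_{JZ_i}^2 \sigma) \wedge \Theta < 0.
\end{equation}
\end{lemm}
\begin{proof}
There are $\alpha, \beta \in \Phi$ with $\alpha + \beta \in \Phi$. Indeed, otherwise no sum or difference of two elements of $\Phi$ would lie in $\pm\Phi$. We would then have $[\fm, \fm] \subset \fl$, and $M$ would be symmetric. In particular $n \geq 3$.

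Suppose that $d\sigma = 0$. The pull-back of $\sigma$ to $K$ is then a closed left-invariant $2$-form. Since $\fk$ is semisimple, there is a unique $\zeta \in \fk$ with $\sigma(\xi, \eta) = \pm\langle \zeta, [\xi, \eta] \rangle$ at $o$, where we use the same sign as for $\omega$. By uniqueness $\zeta$ is fixed by $T$, so $\zeta \in \ft$. Thus $\sigma = \frac{\gamma(\zeta)}{\gamma(\lambda)}\omega$ on $\fm_\gamma$ for each $\gamma \in \Phi$. On the other hand
\[
\sigma(v, Jv) = |d\mu(v)|^2 + |d\mu(Jv)|^2,
\]
so \eqref{eq:root-lengths} gives $\sigma = 2\gamma(\lambda)\omega$ on $\fm_\gamma$. Hence $\gamma(\zeta) = 2\gamma(\lambda)^2$ for all $\gamma \in \Phi$. Taking $\gamma = \alpha, \beta, \alpha + \beta$ yields $\alpha(\lambda)\beta(\lambda) = 0$, which is false. So $d\sigma \neq 0$.

To prove \eqref{eq:trace}, put $X_i = JZ_i = \nabla u_i$. Since $X_i$ is holomorphic, $\cL_{X_i}$ commutes with $dd^c$, and so
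\[
\cL_{X_i}\omega = dd^c u_i, \qquad \cL_{X_i}^2\omega = dd^c |\nabla u_i|^2.
\]
The function $\sum_i |\nabla u_i|^2$ is $K$-invariant, hence constant. Differentiating \eqref{eq:sigma} gives $dd^c\sigma = -\sum_i (dd^c u_i)^2$. Consequently
\[
\sum_i \cL_{X_i}^2\Theta = \sum_i (dd^c u_i)^2 \wedge \omega_{n-3} = -dd^c\sigma \wedge \omega_{n-3}.
\]
Integrating by parts, we obtain
\begin{align*}
\sum_i \int_M (\cL_{X_i}^2\sigma) \wedge \Theta &= -\int_M \sigma \wedge dd^c\sigma \wedge \omega_{n-3} = \int_M d\sigma \wedge d^c\sigma \wedge \omega_{n-3}\\
&= 2\int_M \sqrt{-1}\, \partial\sigma \wedge \overline{\partial\sigma} \wedge \omega_{n-3}.
\end{align*}
The contraction of $\partial\sigma$ with $\omega$ is an invariant $1$-form, so it vanishes by \eqref{eq:no-invariant}. Thus $\partial\sigma$ is a non-zero primitive $(2,1)$-form. By the pointwise Hodge--Riemann relations~\cite[Section 1.2]{Hu}, the last integrand is a negative multiple of $|\partial\sigma|^2 d\mu_g$.
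\end{proof}

\section{Review of some basic facts about the energy and pluriharmonic maps}\label{sec:energy}

In this section $M$ is any closed K\"ahler manifold. For a symmetric $2$-tensor $s$ we have $\frac{1}{2}(\tr_g s)\, d\mu_g = s^J \wedge \Theta$. Hence, for $\phi \in W^{1,2}$ and $a \in G$,
\begin{equation}\label{eq:energy-form}
E(\phi \circ a) = \int_M a^*(\phi^*h)^J \wedge \Theta = \int_M (\phi^*h)^J \wedge (a^{-1})^*\Theta.
\end{equation}

Let $\beta_\phi$ be the restriction of the complexified tensor $\nabla d\phi$ to $T^{1,0}M \times T^{0,1}M$. Then $\phi$ is pluriharmonic if and only if $\beta_\phi = 0$. It is harmonic if and only if $\sum_j \beta_\phi(e_j, \overline{e_j}) = 0$ for unitary frames $e_j$. In holomorphic coordinates $\beta_\phi(\partial_j, \partial_{\overline k}) = \nabla_j \phi_{\overline k}$, an expression that does not involve $g$. It follows that
\begin{equation}\label{eq:beta-natural}
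\beta_{\phi \circ a}(v, \overline w) = \beta_\phi\big(da(v), \overline{da(w)}\big) \qquad \text{for } a \in G.
\end{equation}

\begin{lemm}[See also \cite{Oh}]\label{lemm:closed}
If $\phi$ is pluriharmonic, then $(\phi^*h)^J$ is closed and the $(2,0)$-part of $\phi^*h$ is holomorphic.
\end{lemm}
\begin{proof}
Since $\nabla_l \phi_{\overline k} = 0$, the expression $\partial_l\, h(\phi_j, \phi_{\overline k}) = h(\nabla_l \phi_j, \phi_{\overline k})$ is symmetric in $j$ and $l$. So the real form $(\phi^*h)^J$ is $\partial$-closed, hence closed. For the same reason $\partial_{\overline l}\, h(\phi_j, \phi_k) = 0$.
\end{proof}

We write $Q$ for the second variation of $E$ at a harmonic map, and $Q_0$ for the second variation at $\id: (M, g) \to (M, g)$.

\begin{prop}[\cite{Li}, \cite{Sm}]\label{prop:identity}
Every map $f: M \to M$ homotopic to the identity satisfies $E(f) \geq n\Vol(M) = E(\id)$. Moreover,
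\[
Q_0(X) = \int_M \big(|\nabla X|^2 - \Ric(X, X)\big)\, d\mu_g = \frac{1}{2}\int_M |\cL_X J|^2\, d\mu_g.
\]
\end{prop}

Thus $Q_0$ is the quadratic form of a non-negative elliptic operator with kernel $\fh$, and there is $c_0 > 0$ such that
\begin{equation}\label{eq:coercive}
Q_0(X) = Q_0(X^\perp) \geq c_0\|X^\perp\|_1^2 \qquad \text{for all vector fields } X.
\end{equation}
We also need the following standard sufficient condition for local minimality.

\begin{lemm}\label{lemm:criterion}
Let $\phi: M \to N$ be harmonic, and let $H$ be a compact Lie group of isometries of $N$. Suppose that $Z \mapsto Z \circ \phi$ is injective on the Lie algebra of $H$, with image $\mathcal{K}$. Suppose also that, for some $c > 0$,
\[
Q(V) \geq c \inf_{W \in \mathcal{K}} \|V - W\|_1^2 \qquad \text{for all sections $V$ of } \phi^*TN.
\]
Then $E(\psi) \geq E(\phi)$ for all smooth $\psi$ in a $C^0$ neighborhood of $\phi$.
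\end{lemm}
\begin{proof}
Let $\Pi$ be the $L^2$ projection onto $\mathcal{K}$. It is bounded on $W^{1,2}$, so $Q(V) \geq c'\|V\|_1^2$ whenever $\Pi V = 0$, for some $c' > 0$.

For $\psi$ near $\phi$ in $C^0$ and $k \in H$ near the identity, write $k^{-1} \circ \psi = \exp_\phi V(k, \psi)$. The derivative of $\Pi V(k, \psi)$ in $k$ at $(e, \phi)$ is the isomorphism $Z \mapsto -Z \circ \phi$. By the implicit function theorem we can choose $k$ so that $V = V(k, \psi)$ satisfies $\Pi V = 0$ and is small in $C^0$.

The energy density of $\exp_\phi V$ is a quadratic polynomial in $\nabla V$, with coefficients depending smoothly on $V$. Taylor's formula therefore gives
\[
E(\psi) = E(\exp_\phi V) \geq E(\phi) + \tfrac{1}{2}Q(V) - C\|V\|_{C^0}\|V\|_1^2.
\]
The right-hand side is at least $E(\phi)$ once $\|V\|_{C^0} \leq c'/(2C)$.
\end{proof}

\section{Local minimizers on irreducible Hermitian symmetric spaces}\label{sec:positive}

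Throughout this section $M$ is an irreducible Hermitian symmetric space of compact type. We treat smooth local minimizers and $W^{1,2}$-local minimizers together.

\begin{lemm}\label{lemm:orbit}
If $\phi$ is a local minimizer in either sense, then so is $\phi \circ b$, for all $b$ in a neighborhood $\mathcal{U}$ of the identity in $G$.
\end{lemm}
\begin{proof}
Put $F(a) = E(\phi \circ a)$. By \eqref{eq:energy-form}, $F$ is continuous on $G$. Since $K$ acts by isometries, $F(ak) = F(a)$ for $k \in K$. Hence \eqref{eq:energy-form} and Lemma~\ref{lemm:mean-value} give, for every $b \in G$,
\begin{equation}\label{eq:mean-value}
\int_K F(kbk^{-1})\, dk = \int_K F(kb)\, dk = \int_M (\phi^*h)^J \wedge \int_K (k^{-1})^*(b^{-1})^*\Theta\, dk = F(e).
\end{equation}

Let $\mathcal{V}$ be an open neighborhood of $\phi$ on which $E \geq E(\phi)$. The map $a \mapsto \phi \circ a$ is continuous in the relevant topology, and $K$ is compact. So there is a neighborhood $\mathcal{U}$ of $e$, invariant under conjugation by $K$, with $\phi \circ b \in \mathcal{V}$ for $b \in \mathcal{U}$. For such $b$, the integrand on the left of \eqref{eq:mean-value} is continuous and at least $F(e)$, so it equals $F(e)$ identically. In particular $E(\phi \circ b) = E(\phi)$. Thus $\phi \circ b$ also minimizes $E$ on the open set $\mathcal{V}$.
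\end{proof}

\begin{prop}\label{prop:pluriharmonic}
A local minimizer $\phi$, in either sense, is pluriharmonic on every open set where it is smooth.
\end{prop}
\begin{proof}
Suppose $\phi$ is smooth near $x$. Let $L \subset K$ be the isotropy group of $x$. It is connected because $M$ is simply connected. Let $L^\CC \subset G$ be the connected complex subgroup with Lie algebra $\fl \oplus J\fl$, where $\fl$ is the Lie algebra of $L$. The fields in $\fl \oplus J\fl$ vanish at $x$, so $L^\CC$ fixes $x$. Hence $\rho(b) = db_x$ defines a holomorphic representation of $L^\CC$ on $V = T_x^{1,0}M$.

Take a unitary basis $e_j$ of $V$, and define
\[
\Psi(b, c) = \sum_{j = 1}^n \beta_\phi\big(\rho(b)e_j, \overline{\rho(c)e_j}\big) \in T_{\phi(x)}N \otimes \CC, \qquad b, c \in L^\CC.
\]
For $b \in L^\CC \cap \mathcal{U}$, the map $\phi \circ b$ is smooth near $x$, and it is harmonic there by Lemma~\ref{lemm:orbit}. By \eqref{eq:beta-natural}, this gives $\Psi(b, b) = 0$. Now $\Psi$ is holomorphic in $b$ and antiholomorphic in $c$, so its Taylor coefficients at $(e, e)$ are determined by its restriction to the diagonal. Therefore $\Psi \equiv 0$. Taking $c = e$, we see that the complex linear map
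\[
\End(V) \ni A \longmapsto \sum_{j} \beta_\phi(Ae_j, \overline{e_j})
\]
vanishes on $\rho(L)$. Since $M$ is irreducible, $L$ acts irreducibly on $V$. By Burnside's theorem, $\rho(L)$ spans $\End(V)$. Letting $A$ run through the matrix units, we conclude that $\beta_\phi = 0$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
First, $\phi$ minimizes energy on all sufficiently small balls $B$. Indeed, suppose $\psi = \phi$ outside $B$ and $E(\psi) \leq E(\phi)$. Then
\[
\|d\psi - d\phi\|_{L^2} \leq 2\|d\phi\|_{L^2(B)}, \qquad \|\psi - \phi\|_{L^2} \leq C\Vol(B)^{1/2}.
\]
Both bounds tend to zero with the radius, uniformly in the center. So for small $B$ local minimality gives $E(\psi) = E(\phi)$.

We use the following facts about minimizing maps~\cite{SU}, \cite[Chapters 2 and 3]{Si}. The singular set is closed. At a singular point, rescalings of $\phi$ subconverge to non-constant, homogeneous, minimizing tangent maps $\psi$, and the convergence is smooth wherever $\psi$ is smooth. The subspace $S(\psi)$ of directions in which $\psi$ is translation invariant has dimension at most $2n - 3$. In case of equality $\psi$ is smooth outside $S(\psi)$. If equality never occurs, the singular set has Hausdorff dimension at most $2n - 4$.

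By Proposition~\ref{prop:pluriharmonic}, it remains to rule out a tangent map $\psi: \CC^n \to N$ for which $S = S(\psi)$ has dimension $2n - 3$. Rescaling in holomorphic coordinates preserves the equation $\nabla_j \phi_{\overline k} = 0$, so $\psi$ is pluriharmonic outside $S$. The skew form $\langle J\cdot, \cdot \rangle$ has a non-trivial kernel on the three-dimensional space $S^\perp$. Hence there is a unit vector $v \in S^\perp$ with $Jv \in S$. Then $\nabla d\psi(Jv, Jv) = 0$, and \eqref{eq:pluri} gives $\nabla d\psi(v, v) = 0$.

It follows that, for $p \in S^\perp \setminus \RR v$, the curve $t \mapsto \psi(p + tv)$ is a geodesic. Its speed is constant, and by homogeneity is at most $C/|p + tv|$. Letting $t \to \infty$ shows that the speed is zero. Thus $v \in S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:dimension}]
By Proposition~\ref{prop:pluriharmonic} and Lemma~\ref{lemm:closed}, the form $\eta = (\phi^*h)^J$ is closed and the $(2,0)$-part $q$ of $\phi^*h$ is holomorphic. For $X \in \fh$, the function $q(X^{1,0}, X^{1,0})$ is holomorphic, hence constant. It is zero, because $\chi(M) > 0$ forces $X$ to vanish somewhere. These fields span every tangent space, so $q = 0$ and $\phi^*h$ is $J$-invariant.

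Since $b_2(M) = 1$ and $\int_M \eta \wedge \Theta = E(\phi) > 0$, the class $[\eta]$ is a positive multiple of $[\omega]$. So $\int_M \eta^n > 0$, and the semipositive form $\eta$ is positive on a non-empty open set.
\end{proof}

\section{Stable maps that are not pluriharmonic}\label{sec:examples}

We give three constructions. In the first two, $y$ is the coordinate on $S^1 = \RR/2\pi\mathbb{Z}$, and $\phi: M \to M \times S^1$ is the map $\phi(x) = (x, 0)$. If $M \times S^1$ has a metric $dy^2 + g_y$ with $g_0 = g$, then $\phi$ is an isometric embedding and
\begin{equation}\label{eq:second-ff}
\nabla d\phi = -\tfrac{1}{2}\, \partial_y g_y\big|_{y = 0} \otimes \partial_y.
\end{equation}

\begin{prop}\label{prop:product}
Let $M = M_1 \times M_2$ be a K\"ahler product of closed manifolds of positive dimension. There is a metric on $M \times S^1$ for which $\phi$ minimizes energy in its homotopy class and is not pluriharmonic.
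\end{prop}
\begin{proof}
Write $g = g_1 + g_2$. Choose non-zero $1$-forms $\theta_i$ on $M_i$ with $|\theta_i| \leq 1$, and define the quadratic form
\[
h = dy^2 + g + 2(\sin y)\,\theta_1\theta_2 + (\sin^2 y)(\theta_1^2 + \theta_2^2).
\]
Then
\[
h - dy^2 - g_1 = (g_2 - \theta_2^2) + \big(\theta_2 + (\sin y)\theta_1\big)^2 + (\sin^2 y)\theta_2^2 \geq 0,
\]
and likewise with the indices exchanged. So $h$ is a Riemannian metric, and both projections $M \times S^1 \to M_i$ are $1$-Lipschitz.

Let $\psi = (\psi_1, \psi_2, \psi_3)$ be homotopic to $\phi$, and let $d_i$ denote differentiation along $M_i$. We have $|d\psi|^2 \geq |d_1\psi_1|^2 + |d_2\psi_2|^2$. The restriction of $\psi_i$ to each slice parallel to $M_i$ is homotopic to the identity of $M_i$. Applying Proposition~\ref{prop:identity} on the slices and integrating gives $E(\psi) \geq n\Vol(M) = E(\phi)$.

Finally, take $v = \theta_1^\sharp + \theta_2^\sharp$ at a point where neither form vanishes. Then $\theta_i(Jv) = 0$, so by \eqref{eq:second-ff} the left-hand side of \eqref{eq:pluri} is $-|\theta_1|^2|\theta_2|^2\partial_y \neq 0$.
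\end{proof}

For a symmetric tensor $B$ and a vector field $X$, put $\langle B, \nabla X \rangle = \sum_i B(\nabla_{e_i}X, e_i)$, where $e_i$ is a real orthonormal frame.

\begin{prop}\label{prop:prescribed}
Let $M$ be a closed K\"ahler manifold. Let $B \not\equiv 0$ be a smooth, trace-free, $J$-invariant symmetric $2$-tensor such that
\begin{equation}\label{eq:orthogonal}
\langle B, \nabla X \rangle \equiv 0 \qquad \text{for all } X \in \fh.
\end{equation}
Then there is a metric $h$ on $M \times S^1$, invariant under the isometries of $M$ that preserve $B$, for which $\phi$ is harmonic but not pluriharmonic, and
\begin{equation}\label{eq:prescribed-stable}
Q(X + w\partial_y) \geq \frac{c_0}{2}\|X^\perp\|_1^2 + \|w\|_1^2
\end{equation}
for all vector fields $X$ and functions $w$ on $M$. In particular $\phi$ is stable.
\end{prop}
\begin{proof}
For $\Lambda > 0$, set
\[
h = dy^2 + g + \chi(y)\big(2yB + \Lambda y^2 g\big).
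\]
Here $0 \leq \chi \leq 1$ is a cut-off function that equals $1$ near $0$, and whose support is so small that $h$ is positive definite. By \eqref{eq:second-ff} we have $\nabla d\phi = -B \otimes \partial_y$. So $\phi$ is harmonic because $B$ is trace-free, and is not pluriharmonic because $B$ is $J$-invariant and non-zero.

Let $f_t$ be the flow of $X$ and consider $\phi_t = (f_t, tw)$. Since $\tr_g B = 0$,
\[
\tr_g f_t^*B = t\tr_g \cL_X B + O(t^2) = 2t\langle B, \nabla X \rangle + O(t^2).
\]
Hence
\[
E(\phi_t) = E(f_t) + \frac{t^2}{2}\int_M \big(|dw|^2 + 4w\langle B, \nabla X \rangle + 2n\Lambda w^2\big)\, d\mu_g + O(t^3).
\]
By \eqref{eq:orthogonal} we may replace $X$ by $X^\perp$ in the middle term, and
\[
4\Big|\int_M w\langle B, \nabla X^\perp \rangle\, d\mu_g\Big| \leq \frac{c_0}{2}\|X^\perp\|_1^2 + \frac{8\|B\|_\infty^2}{c_0}\int_M w^2\, d\mu_g.
\]
Together with \eqref{eq:coercive}, this proves \eqref{eq:prescribed-stable} as soon as $2n\Lambda \geq 1 + 8\|B\|_\infty^2/c_0$.
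\end{proof}

\begin{coro}\label{coro:prescribed}
\begin{enumerate}
\item[(a)] An irreducible Hermitian symmetric space of compact type other than $\CC\PP^n$ admits a stable harmonic map that is not pluriharmonic.
\vskip 1mm
\item[(b)] A flat complex torus of dimension $n \geq 2$ admits a map that minimizes energy in a $C^0$ neighborhood and is not pluriharmonic.
\end{enumerate}
\end{coro}
\begin{proof}
For (a), view the isotropy algebra $\fl_x$ as a subalgebra of $\mathfrak{u}(T_xM)$. It contains $J$. Every Killing field is the sum of one that vanishes at $x$ and one whose covariant derivative vanishes at $x$. Hence $\nabla Z(x) \in \fl_x$ for all $Z \in \fk$.

Let $\mathcal{B}_x$ be the orthogonal complement of $J\fl_x$ in the space of symmetric endomorphisms commuting with $J$. These spaces form a homogeneous vector bundle $\mathcal{B}$ of rank $n^2 - \dim\fl_x$. If the rank were zero, the isotropy group would act transitively on the unit sphere. Then $M$ would have constant positive holomorphic sectional curvature, and would be $\CC\PP^n$. So $\mathcal{B}$ has a smooth section $B \not\equiv 0$.

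This section is trace-free, since $J \in \fl_x$. It is orthogonal to $\nabla Z$, which is skew, and to $\nabla(JZ) = J\nabla Z$, for every $Z \in \fk$. As $\fh = \fk \oplus J\fk$, condition \eqref{eq:orthogonal} holds and Proposition~\ref{prop:prescribed} applies.

For (b), the space $\fh$ consists of the parallel fields. Let $B$ be any non-zero parallel, trace-free, $J$-invariant symmetric tensor; one exists because $n \geq 2$. The metric of Proposition~\ref{prop:prescribed} is then invariant under the translations of $M$. By \eqref{eq:prescribed-stable}, Lemma~\ref{lemm:criterion} applies with $H$ the group of translations.
\end{proof}

In the last construction the target is $M$ itself. Let
\[
\kappa = \sum_i \big(du_i^2 + (d^c u_i)^2\big),
\]
so that $\kappa^J$ is the form $\sigma$ of \eqref{eq:sigma}. For small $\ep$, the tensor $h_\ep = g - \ep\kappa$ is a $K$-invariant Hermitian metric.

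\begin{prop}\label{prop:flag}
Suppose that $M$ is simply connected and homogeneous, that $\fk$ is simple, and that $M$ is not Hermitian symmetric. For all small $\ep > 0$, the map $\id: (M, g) \to (M, h_\ep)$ minimizes energy in a $C^0$ neighborhood and is not pluriharmonic.
\end{prop}
\begin{proof}
The tension field of this map is $K$-invariant, so it vanishes by \eqref{eq:no-invariant}. By Lemma~\ref{lemm:trace} the form $h_\ep^J = \omega - \ep\sigma$ is not closed. So the map is not pluriharmonic, by Lemma~\ref{lemm:closed}.

The energy depends linearly on the target metric. The second variation is therefore $Q_\ep = Q_0 - \ep P$, where
\[
P(X) = \frac{d^2}{dt^2}\Big|_{t = 0}\, \frac{1}{2}\int_M \tr_g f_t^*\kappa\, d\mu_g
\]
and $f_t$ is the flow of $X$. Being a multiple of the difference of two second variations, $P$ is a bounded quadratic form on $W^{1,2}$. The elements of $\fk$ are Killing fields of every $h_\ep$, hence Jacobi fields. So they lie in the kernel of $P$.

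For $X \in \fh$, the flow is holomorphic and $P(X) = \int_M (\cL_X^2\sigma) \wedge \Theta$. The quadratic form $Z \mapsto P(JZ)$ on the simple algebra $\fk$ is $K$-invariant, and its trace is negative by Lemma~\ref{lemm:trace}. Hence $P(JZ) = -p|Z|^2$ for some $p > 0$.

Write an arbitrary vector field as $X = Z' + JZ + X^\perp$ with $Z, Z' \in \fk$. By \eqref{eq:coercive} there is a constant $C$, independent of $\ep$, such that
\begin{align*}
Q_\ep(X) &\geq c_0\|X^\perp\|_1^2 + \ep p|Z|^2 - C\ep\big(2|Z|\,\|X^\perp\|_1 + \|X^\perp\|_1^2\big)\\
&\geq \Big(c_0 - C\ep - \frac{2C^2\ep}{p}\Big)\|X^\perp\|_1^2 + \frac{\ep p}{2}|Z|^2.
\end{align*}
For small $\ep$, this is at least a positive constant times $\|X - Z'\|_1^2$. Lemma~\ref{lemm:criterion} now applies with $H = K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ``if'' part of (a) is Proposition~\ref{prop:pluriharmonic}. For the converse, suppose $M$ is not an irreducible Hermitian symmetric space of compact type. By Proposition~\ref{prop:structure}, one of the following holds: $M$ is a non-trivial K\"ahler product; $M$ is a flat torus; or $M$ is simply connected and non-symmetric, with $\fk$ simple. In these three cases a local minimizer that is not pluriharmonic is given by Proposition~\ref{prop:product}, Corollary~\ref{coro:prescribed}(b) and Proposition~\ref{prop:flag}, respectively.

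The ``if'' part of (b) is the theorem of Ohnita~\cite{Oh}. Conversely, suppose all stable harmonic maps from $M$ are pluriharmonic. Local minimizers are stable, so by (a), $M$ is an irreducible Hermitian symmetric space of compact type. By Corollary~\ref{coro:prescribed}(a), it is $\CC\PP^n$.
\end{proof}

\end{document}
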